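\documentclass[12pt,oneside]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}[chapter]
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{keyclaim}{Key Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

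\title{Complete Subvarieties of Siegel Modular Varieties in Characteristic $p$ and Serre--Tate Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every positive characteristic the largest dimension of a complete subvariety through a very general point of the moduli space of principally polarized abelian $g$-folds is $g-1$, and that the same upper bound holds for curves of compact type. The bound comes from a transcendence theorem for Serre--Tate parameters.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Motivation: Complete Families of Abelian Threefolds}

How many parameters can a family of abelian varieties in characteristic $p$ have before one of its members is forced to degenerate? The question first becomes interesting for threefolds, so we start there.

Let $\A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over an algebraically closed field. The curve $\A_1$ is affine, and $\A_2$ contains complete curves but no complete surfaces. The variety $\A_3$ has dimension 6 and the boundary of its minimal compactification has dimension 3. Cutting with four hypersurfaces therefore produces a complete surface through any given point.

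Over $\mathbf{C}$ one can do no better: Keel and Sadun \cite{KS03} proved Oort's conjecture that $\A_3$ contains no complete threefold. In characteristic $p$ this is false, since the abelian varieties of $p$-rank zero form one \cite{Oo74,Ko75}. These abelian varieties are very special, and one would like to know whether complete threefolds are confined to special loci or whether there are enough of them to sweep out $\A_3$.

For larger $g$ the gap widens. Hypersurface sections give complete subvarieties of dimension $g-1$ through every point. In the other direction, van der Geer \cite{vdG99} proved in every characteristic that a complete subvariety has dimension at most $g(g-1)/2$, and the $p$-rank zero locus attains this bound. Over $\mathbf{C}$, Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST24} showed that the maximum at a very general point is $g-1$. In characteristic $p$ we know of no earlier improvement on $g(g-1)/2$, even at a very general point of $\A_3$.

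Neither of the complex proofs carries over as it stands. That of \cite{KS03} uses the semipositivity of the Hodge bundle, which fails in characteristic $p$ \cite{MB81}. That of \cite{GMST24} uses the complex uniformization and the Ax--Schanuel theorem \cite{MPT19}.

\section{Complete Subvarieties Through a Very General Point}

Let $p$ be any prime and let $K$ be an algebraically closed field of characteristic $p$. We call a $K$-point of a variety over $\Fbar$ \emph{very general} if it lies on none of the countably many proper closed subvarieties defined over $\Fbar$. Our main result is the following.

\begin{mainthm}\label{MT:Ag}
A complete subvariety of $\A_{g,K}$ which contains a very general point has dimension at most $g-1$. Every point of $\A_{g,K}$ lies on a complete subvariety of dimension $g-1$.
\end{mainthm}

The field $\Fbar$ has no very general points, but the theorem has the following consequence there. Degrees are taken in a fixed projective embedding of the minimal compactification.

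\begin{maincor}\label{MC:degree}
For every integer $d$ there is a proper closed subset of $\A_{g,\Fbar}$ which contains all complete subvarieties of dimension at least $g$ and degree at most $d$.
\end{maincor}

The method applies equally to the moduli space $\M_g^{\mathrm{ct}}$ of stable curves of compact type. In characteristic $p$ its largest complete subvarieties have dimension $2g-3$, and the $p$-rank zero locus is again an example \cite{FG04}.

\begin{mainthm}\label{MT:Mg}
For $g\geq2$, a complete subvariety of $\M_{g,K}^{\mathrm{ct}}$ which contains a very general point has dimension at most $g-1$.
\end{mainthm}

Both theorems are cases of one criterion. Let $k$ be algebraically closed of characteristic $p$ and let $X\subset\A_{g,k}$ be a closed subvariety whose generic point is ordinary. The absolute Galois group of $k(X)$ acts on the $p$-adic Tate module $T\simeq\Z_p^g$ of the generic abelian variety. We say that $X$ has \emph{large monodromy} if every open subgroup acts irreducibly on $\Sym^2T\otimes\Q_p$. We call a point \emph{split} if the corresponding abelian variety contains an elliptic curve.

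\begin{mainthm}\label{MT:criterion}
Let $X\subset\A_{g,k}$ be generically ordinary with large monodromy, and suppose that the split points of $X(k)$ are Zariski dense. Let $K\supset k$ be algebraically closed and let $Z\subset X_K$ be a complete subvariety such that $Z\to X$ is dominant. Then $\dim Z\leq g-1$.
\end{mainthm}

We should say how these results stand in relation to earlier work, and what they leave open.
\begin{itemize}
\item The idea of intersecting a complete subvariety with loci of split abelian varieties, and then using that $\A_1$ is affine, is taken from \cite{GMST24}.
\item Over $\mathbf{C}$, the bound $g-1$ is proved in \cite{GMST24} for every Hodge generic complete subvariety. We do not prove the analog of this stronger statement over $\Fbar$. Theorem \ref{MT:criterion} with $Z=X$ gives it, for generically ordinary $Z$ with large monodromy, provided that the split points of $Z$ are dense. This density is predicted by the just-likely intersection conjecture \cite[Conjecture 1]{AHS24}. See \cite{MST22,JSY26} for results on curves.
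\item Our transcendence theorem descends from that of Ax \cite{Ax71}. Other statements of Ax--Schanuel type in characteristic $p$ are due to Kowalski \cite{Kow14} and to Binyamini, Novikov and Saettone \cite{BNS26}. The consequence that we draw from it is an analog of the theorem of Andr\'e, Corvaja, Zannier and Gao on the generic rank of the Betti map \cite{ACZ20}.
\item Serre--Tate parameters in families, and their interaction with monodromy, were studied by Chai \cite{Ch03}. The use of points isogenous to a power of an elliptic curve is familiar from the work of Chai and Oort \cite{CO06}.
\end{itemize}

\section{Split Points and Serre--Tate Parameters}

The proof of Theorem \ref{MT:criterion} runs as follows. The formal neighborhood of an ordinary point of $\A_g$ is a formal torus, with characters $q(x,y)=q(y,x)$ for $x,y\in T$. Suppose that the point is a product $E\times A'$, and let $v$ generate the Tate module of the elliptic curve $E$. A deformation remains a product when
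\begin{equation*}
q(v,y)=1\qquad\text{for all }y\in T(A').
\end{equation*}
These are $g-1$ conditions. On the locus which they define, the one remaining parameter $q(v,v)$ measures the deformation of $E$.

If $Z$ is a $g$-dimensional subvariety through our point, the $g-1$ conditions cut out at least a curve in $Z$. If $Z$ is complete then so is this curve, and $E$ cannot vary along it. So the $g$th condition $q(v,v)=1$ comes for free, and the map
\begin{equation*}
q(v,\cdot):\hat Z\to\hat{\mathbf{G}}_m^{\,g}
\end{equation*}
has a fiber of positive dimension. When split points are dense, a compactness argument carries this conclusion over to a generic point. It is then contradicted by the following statement, which is Proposition \ref{P:rank} in the text.

\begin{keyclaim}
If $Z$ has dimension $g$ and dominates a variety with large monodromy, then at a generic point of $Z$ the fiber of $q(v,\cdot)$ has dimension zero, for every $v\neq0$.
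\end{keyclaim}

The parameters $q(v,y)$ are not algebraic functions on $Z$, but they are algebraic modulo $p^n$th powers for each $n$. To see what to expect, pretend that they are algebraic. A fiber of positive dimension is then an algebraic subvariety along which a nontrivial character of the torus is constant. The characters which are constant along these subvarieties form a module for an open subgroup of the monodromy group. By irreducibility all characters are constant, which is absurd.

In general we consider the field $L_n$ generated by the $p^n$th powers and the parameters $q(v,y)$. There are two cases.
\begin{enumerate}
\item If $\bigcap L_n$ contains a nonconstant function, we restrict to its level sets and use induction.
\item If not, we let differential operators act on the parameters. Their logarithmic derivatives are locally constant functions of $y\in T$, and we show that these functions span an algebra. Unless some nontrivial character is constant, the Stone--Weierstrass theorem then says that they span all locally constant functions. Counting lengths shows that the fibers have the expected dimension.
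\end{enumerate}

\section{Overview and Advice for the Reader}

Chapter \ref{C:ST} collects what we need from Serre--Tate theory. The transcendence theorem and the key claim are proved in Chapter \ref{C:Ax}. Its first two sections concern only fields, and can be read immediately after Section \ref{S:taylor}. Chapter \ref{C:split} deals with split points and is independent of Chapter \ref{C:Ax}. The main theorems are deduced in Chapter \ref{C:end}.

\section{Notation and Conventions}

The field $k$ is algebraically closed of characteristic $p$. We assume $g\geq2$, as there is nothing to prove for $g=1$. Varieties are integral. We fix $N\geq3$ prime to $p$ and from now on write $\A_g$ for the fine moduli scheme with symplectic level $N$ structure, a smooth quasi-projective variety. A finite surjective map changes neither dimensions nor completeness, so the level plays no role in the theorems.

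Abelian schemes carry principal polarizations, and $f^\dagger$ is the adjoint of a homomorphism $f$. A \emph{complete local ring} will mean a complete noetherian local algebra $(R,\m)$ over an algebraically closed field of characteristic $p$ which is also its residue field. For a free $\Z_p$-module $T$ we regard $\Sym^2T$ as a quotient of $T\otimes T$, and we call $v\in T$ \emph{primitive} if $v\notin pT$.

\chapter{Serre--Tate Parameters}\label{C:ST}

We need Serre--Tate parameters both over complete local rings and over function fields, so we define them by Kummer theory. Nothing in this chapter is new.

\section{Definitions}

For a ring $R$ of characteristic $p$ put
\begin{equation*}
\Lambda(R)=\varprojlim_n R^\times/(R^\times)^{p^n}.
\end{equation*}
This is a $\Z_p$-module, written multiplicatively. For a complete local ring the natural map $1+\m\to\Lambda(R)$ is an isomorphism.

Let $A$ be an ordinary abelian scheme over an $\mathbf{F}_p$-scheme $S$, and let $T_n$ be the \'etale quotient of $A[p^n]$. The polarization gives an exact sequence
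\begin{equation*}
0\to\Hom(T_n,\mu_{p^n})\to A[p^n]\to T_n\to0.
\end{equation*}
For $x,y\in T_n(S)$ we take the fiber over $x$ and push it out along evaluation at $y$. The result is a class
\begin{equation*}
q_n(x,y)\in H^1_{\mathrm{fppf}}(S,\mu_{p^n}).
\end{equation*}
These classes are bilinear, and compatible with base change and with change of $n$. If $S=\Spec R$ with $R$ strictly henselian, they assemble to a $\Z_p$-bilinear pairing
\begin{equation*}
q=q_A:T\times T\to\Lambda(R),\qquad T=T(A)=\varprojlim T_n(R).
\end{equation*}

For a complete local ring this is the pairing of \cite[\S2]{Ka81}, up to an inversion which will not matter. Indeed, the fiber over $x$ is the torsor of $p^n$th roots of the point of the formal group which is attached to $x$ there, up to sign. So we have the following theorem of Serre and Tate \cite[Theorem 2.1]{Ka81}.

\begin{thm}\label{T:ST}
Let $R$ be a complete local ring and let $A$, $A'$ be abelian schemes over $R$ with ordinary special fibers $A_0$, $A_0'$.
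\begin{enumerate}
\item The pairing $q_A:T(A)\times T(A)\to1+\m$ is symmetric. The assignment $A\mapsto q_A$ is a bijection from polarized deformations of $A_0$ to symmetric pairings, and the constant deformation corresponds to the trivial pairing.
\item A homomorphism $f:A_0'\to A_0$ lifts to $A'\to A$ if and only if
\begin{equation*}
q_A(fx,y)=q_{A'}(x,f^\dagger y)\qquad\text{for all }x\in T(A'),\ y\in T(A).
\end{equation*}
\end{enumerate}
\end{thm}

Note that $q(x,y)$ modulo $\m^{p^n}$ depends only on $x$ and $y$ modulo $p^n$.

\begin{defn}
For $A/R$ as in the theorem and $v\in T$, let $I_v\subset R$ be the ideal generated by the elements $q(v,y)-1$ for $y\in T$. For a hyperplane $H\subset T\otimes\Q_p$, let $I_{v,H}$ be the ideal generated by those with $y\in H\cap T$.
\end{defn}

It is enough to let $y$ run through a basis, so $I_{v,H}$ is generated by $g-1$ elements.

\section{Deforming an Elliptic Curve Inside an Abelian Variety}

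Let $S$ be a $k$-scheme of finite type, let $A/S$ be an abelian scheme of dimension $g$, and let $z\in S(k)$ be an ordinary point. Suppose that $b:E\to A_z$ is a nonzero homomorphism from an elliptic curve. Then $E$ is ordinary and $b^\dagger b$ is a positive integer $d$. The endomorphism $\varepsilon=bb^\dagger$ satisfies $\varepsilon^\dagger=\varepsilon$ and $\varepsilon^2=d\varepsilon$. Hence
\begin{equation}\label{E:decomp}
T\otimes\Q_p=\Q_pv\oplus H,
\end{equation}
where $v\in T$ is primitive, $\varepsilon v=dv$, and $H=\ker\varepsilon$.

\begin{lem}\label{L:W}
There are a $k$-scheme $W$ of finite type, a quasi-finite map $W\to S$, a point $w\in W(k)$ over $z$, and an endomorphism of $A_W$ with the following properties.
\begin{enumerate}
\item The endomorphism equals $\varepsilon$ at $w$, and in every geometric fiber its image is an elliptic curve.
\item We have $\hat\cO_{W,w}=\hat\cO_{S,z}/J$ for an ideal $J\subset I_{v,H}$.
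\end{enumerate}
\end{lem}

\begin{proof}
The endomorphisms of $A$ are represented by a scheme which is unramified and locally of finite type over $S$. Let $W$ be a connected affine neighborhood of its point $w=(z,\varepsilon)$. For a prime $l\neq p$, the rank of an endomorphism on the $l$-adic Tate module is locally constant. This gives 1.

By Theorem \ref{T:ST} we have $\hat\cO_{W,w}=\hat\cO_{S,z}/J$, where $J$ is generated by the elements $q(\mu)-1$ for
\begin{equation*}
\mu=\varepsilon x\cdot y-x\cdot\varepsilon y\in\Sym^2T.
\end{equation*}
Writing $x=x_1+x_2$ and $y=y_1+y_2$ according to \eqref{E:decomp}, we find $\mu=d(x_1y_2-x_2y_1)\in v\cdot H$. Multiplication by $v$ from $T$ to $\Sym^2T$ is injective modulo $p$, so in fact $\mu\in v\cdot(H\cap T)$. Hence $J\subset I_{v,H}$.
\end{proof}

\section{Taylor Expansions}\label{S:taylor}

Let $C$ be an algebraically closed field of characteristic $p$. Let $L$ be a separable closure of a finitely generated extension of $C$ of transcendence degree $m$, and let $\Omega$ be an algebraic closure of $L$. We will use two standard facts. First, $\bigcap_nL^{p^n}=C$. Second, every element of $L$ outside $L^p$ has nonzero differential, and so belongs to a separating transcendence basis of $L/C$.

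Choose a separating transcendence basis $x_1,\ldots,x_m$ and put $S=L[[t_1,\ldots,t_m]]$. There is a unique homomorphism of $C$-algebras
\begin{equation*}
\delta:L\to S
\end{equation*}
which is the identity modulo $(t_1,\ldots,t_m)$ and sends $x_i$ to $x_i+t_i$. The map $a\otimes b\mapsto a\,\delta(b)$ induces
\begin{equation}\label{E:Sn}
L\otimes_{L^{p^n}}L\simeq S_n:=S/(t_1^{p^n},\ldots,t_m^{p^n}).
\end{equation}
Indeed it is surjective, and both sides have dimension $p^{nm}$ over $L$. Since $S=\varprojlim S_n$, the pair $(S,\delta)$ is independent of the choice of the $x_i$. We also see that $\delta(b)=b$ in $S_n$ if and only if $b\in L^{p^n}$. In particular
\begin{equation}\label{E:const}
\delta(b)=b\text{ in }S\quad\Longleftrightarrow\quad b\in C.
\end{equation}

If $\alpha\in\Lambda(L)$ is represented modulo $p^n$th powers by $\alpha_n\in L^\times$, we put
\begin{equation*}
D\alpha=\lim_n\ \delta(\alpha_n)/\alpha_n\in1+(t_1,\ldots,t_m).
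\end{equation*}
The image of $D\alpha$ in $S_n$ is $\alpha_n^{-1}\otimes\alpha_n$. Thus $D$ is an injective map of $\Z_p$-modules, and in particular $\Lambda(L)$ is torsion free. As $\Omega$ is perfect, $D$ is the map $\Lambda(L)\to\Lambda(\Omega[[t_1,\ldots,t_m]])$ induced by $\delta$. Compatibility with base change therefore gives the following.

\begin{lem}\label{L:taylor}
Let $A/L$ be an ordinary abelian variety. The deformation $\delta^*A$ of $A_\Omega$ over $\Omega[[t_1,\ldots,t_m]]$ has Serre--Tate pairing $D\circ q_A$. In particular $q_A$ is symmetric.
\end{lem}

\chapter{Transcendence of Serre--Tate Parameters}\label{C:Ax}

In this chapter we prove the key claim of the introduction. We keep the notation of Section \ref{S:taylor}. Let $G$ be a free $\Z_p$-module with basis $a_1,\ldots,a_g$ and let $q:G\to\Lambda(L)$ be any $\Z_p$-linear map. Put
\begin{equation*}
u_i=Dq(a_i)-1,\qquad I=(u_1,\ldots,u_g)\subset S,\qquad e=\dim S/I.
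\end{equation*}
If $C\subset C'\subset\Omega$ is an algebraically closed field, then $LC'$ is a separable closure of a finitely generated extension of $C'$. So Section \ref{S:taylor} also applies to $LC'/C'$.

\begin{thm}\label{T:Ax}
Suppose that $e>\max(0,m-g)$. Then there are an algebraically closed field $C\subset C'\subsetneq\Omega$ and a nonzero $a\in G$ such that $q(a)$ becomes trivial in $\Lambda(LC')$.
\end{thm}

\section{An Algebra of Locally Constant Functions}

Let $L_n\subset L$ be the field generated over $L^{p^n}$ by representatives of the $q(a_i)$ modulo $p^n$th powers. It does not depend on the representatives, and
\begin{equation*}
L\supset L_1\supset L_2\supset\cdots\supset C.
\end{equation*}

\begin{prop}\label{P:main}
If $q$ is injective and $\bigcap_nL_n=C$, then $e\leq m-g$.
\end{prop}

We assume these two hypotheses for the rest of the section. Let $\cF_n$ be the space of functions $G/p^nG\to L$, so that $\cF=\bigcup\cF_n$ is the algebra of locally constant functions on $G$. For an $L^{p^n}$-linear map $\phi:L\to L$ define $f_\phi\in\cF_n$ by
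\begin{equation*}
f_\phi(a)=\phi(q_a)/q_a,
\end{equation*}
where $q_a\in L^\times$ is any representative of $q(a)$ modulo $p^n$th powers. These functions form an $L$-subspace $V_n\subset\cF_n$, and $V_n\subset V_{n+1}$. Put $V=\bigcup V_n$.

By \eqref{E:Sn}, the maps $\phi$ correspond to the $L$-linear functionals on $S_n$. So $V_n$ consists exactly of the functions obtained by applying such a functional to $Dq(a)\in S_n$.

\begin{lem}\label{L:V}
We have $V=\cF$.
\end{lem}

\begin{proof}
We first show that $V$ is spanned by functions with values in $C$. Using a basis of $L$ over $L_n$, we can write any $L^{p^n}$-linear $\phi$ as an $L$-linear combination of such maps with values in $L_n$. Since $q_a\in L_n$, it follows that $V_n$ is spanned by $L_n$-valued functions.

Now fix $n$. As $\cF_n$ is finite dimensional, $V\cap\cF_n=V_{n'}\cap\cF_n$ for all large $n'$. This is an intersection of two subspaces of $\cF_{n'}$ which are defined over $L_{n'}$, so it is defined over $L_{n'}$. Hence the reduced echelon basis of $V\cap\cF_n\subset L^{G/p^nG}$ has entries in $L_{n'}$ for all large $n'$. Its entries therefore lie in $C$.

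Next we show that $V$ is an algebra. It contains $1=f_{\mathrm{id}}$. Let $\phi$ and $\psi$ be $L^{p^n}$-linear, and suppose that $f_\phi$ has values in $C\subset L^{p^n}$. Then
\begin{equation*}
\psi(\phi(q_a))=\psi(f_\phi(a)\,q_a)=f_\phi(a)\,\psi(q_a),
\end{equation*}
so $f_\phi f_\psi=f_{\psi\phi}\in V$. As such $f_\phi$ span $V$, it is closed under multiplication.

Finally, $V$ separates the points of $G$, because $D\circ q$ is injective. The characteristic function of a level set of any $f\in V$ is a polynomial in $f$. So the open and closed subsets of $G$ whose characteristic functions lie in $V$ form a Boolean algebra which separates points. By compactness it contains every open and closed subset.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Let $\ell_n=\dim_LS_n/IS_n$. We compute the dimension of $S_n/(u_1^p,\ldots,u_g^p)$ in two ways.

Let $R_n\subset S_n$ be the $L$-subalgebra generated by the $u_i$. Under \eqref{E:Sn} it is $L\otimes_{L^{p^n}}L_n$. Hence $S_n$ is a free $R_n$-module, necessarily of rank $\ell_n$. The map $[a]\mapsto Dq(a)$ is a surjection
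\begin{equation*}
L[G/p^nG]\to R_n
\end{equation*}
whose kernel is the annihilator of $V_n$. By Lemma \ref{L:V} we have $\cF_1\subset V_n$ for large $n$. The kernel is then contained in that of $L[G/p^nG]\to L[G/pG]$, which is generated by the elements $([a_i]-1)^p$. Thus $R_n/(u_1^p,\ldots,u_g^p)\simeq L[G/pG]$, and by freeness
\begin{equation*}
\dim_LS_n/(u_1^p,\ldots,u_g^p)=p^g\ell_n.
\end{equation*}

On the other hand, $S_n/(u_1^p,\ldots,u_g^p)$ is the pullback of $S_{n-1}/IS_{n-1}$ along the Frobenius of $S$. This map is flat because $S$ is regular, and the pullback of the residue field has length $p^m$. So the same dimension equals $p^m\ell_{n-1}$.

We conclude that $\ell_n=p^{m-g}\ell_{n-1}$ for all large $n$. But $\ell_n$ is at least the length of $S/(I+(t_1,\ldots,t_m)^{p^n})$. By the Hilbert--Samuel theorem this is at least $cp^{ne}$ for some $c>0$. Hence $e\leq m-g$.
\end{proof}

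\section{Inductive Step}

\begin{proof}[Proof of Theorem \ref{T:Ax}]
We use induction on $m$. The hypothesis forces $m\geq e\geq1$, so $C\neq\Omega$. If $q$ is not injective we take $C'=C$. Otherwise Proposition \ref{P:main} provides an element $f\in\bigcap L_n$ outside $C$.

The two maps $L_n\to S_n/IS_n$ given by $\delta$ and by the inclusion of constants agree on $L^{p^n}$ and on the representatives of the $q(a_i)$. They are therefore equal. So $\delta(f)-f$ lies in $I+(t_1^{p^n},\ldots,t_m^{p^n})$ for every $n$, and hence in $I$.

Write $f=x^{p^s}$ with $x\notin L^p$, and choose the separating transcendence basis so that $x_m=x$. Then
\begin{equation*}
t_m^{p^s}=\delta(f)-f\in I.
\end{equation*}
Let $C_1$ be the algebraic closure of $C(x_m)$ in $\Omega$. Then $x_1,\ldots,x_{m-1}$ is a separating transcendence basis of $LC_1/C_1$. By uniqueness, the restriction to $L$ of the corresponding Taylor expansion is obtained from $\delta$ by setting $t_m=0$. Since $t_m$ is nilpotent in $S/I$, the map $G\to\Lambda(LC_1)$ has the same invariant $e$ as $q$. We still have $e>\max(0,m-1-g)$, and the inductive hypothesis applied to $LC_1/C_1$ finishes the proof.
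\end{proof}

\section{Families With Large Monodromy}\label{S:family}

Let $X\subset\A_{g,k}$ be a generically ordinary closed subvariety. By a \emph{covering family} of relative dimension $m$ we mean an affine $k$-variety $B$ and a closed subvariety $\cZ\subset B\times X$, dominant over both factors, such that the generic fiber of $\cZ\to B$ is geometrically integral of dimension $m$. Let $A/\cZ$ be the pullback of the universal abelian scheme.

For an ordinary geometric point $z$ of $\cZ$, let $R_z$ be the completed local ring at $z$ of the geometric fiber of $\cZ\to B$ through $z$. It carries a deformation of $A_z$, and hence ideals $I_v$ for $v\in T(A_z)$. Let $\Omega$ be an algebraic closure of $k(\cZ)$, and let $\eta\in\cZ(\Omega)$ be the geometric generic point.

\begin{prop}\label{P:rank}
If $X$ has large monodromy, then for every nonzero $v\in T=T(A_\eta)$ we have
\begin{equation*}
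\dim R_\eta/I_v\leq\max(0,m-g).
\end{equation*}
\end{prop}

\begin{proof}
Let $C\subset\Omega$ be the algebraic closure of $k(B)$, and let $L\subset\Omega$ be the separable closure of $k(\cZ)C$. Choose a separating transcendence basis $x_1,\ldots,x_m$ of $k(\cZ)/k(B)$. It is also one for $L/C$. The ring $R_\eta$ is the completion of $\Omega\otimes_{k(B)}k(\cZ)$ along the kernel of multiplication. So $R_\eta=\Omega[[t_1,\ldots,t_m]]$ with $t_i=1\otimes x_i-x_i\otimes1$, and the structure map $k(\cZ)\to R_\eta$ is $\delta$. By Lemma \ref{L:taylor}, $\dim R_\eta/I_v$ is the invariant $e$ of the map
\begin{equation*}
q_A(v,\cdot):T\to\Lambda(L).
\end{equation*}

Suppose that $e>\max(0,m-g)$. Theorem \ref{T:Ax} gives an algebraically closed field $C\subset C'\subsetneq\Omega$ and a nonzero $a\in T$ such that $v\cdot a$ lies in
\begin{equation*}
M=\ker\big(q_A:\Sym^2T\to\Lambda(L')\big),\qquad L'=LC'.
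\end{equation*}
So $M\neq0$. It is saturated because $\Lambda(L')$ is torsion free.

Choose a transcendence basis of $C'/k$. It is finite, so its pointwise stabilizer $\Gamma$ in $\Aut(\Omega/k(\cZ))$ is open. The group $\Gamma$ preserves $C'$, and hence also $L'$, which is the separable closure of $k(\cZ)C'$. Since $A$ is defined over $k(\cZ)$, we have $q_A(\sigma x,\sigma y)=\sigma q_A(x,y)$ in $\Lambda(L')$ for $\sigma\in\Gamma$. Thus $M$ is stable under $\Gamma$. The image of $\Gamma$ in the absolute Galois group of $k(X)$ is open, because $k(\cZ)$ is finitely generated over $k(X)$. Large monodromy now gives $M=\Sym^2T$.

Let $\delta'$ be the Taylor expansion of $L'/C'$. By Lemma \ref{L:taylor} and Theorem \ref{T:ST}, the deformation $\delta'^*A$ is constant, together with its polarization and level structure. Since $\A_g$ is a fine moduli space, $\delta'(f)=f$ for all $f\in k(X)$. By \eqref{E:const} this means $k(X)\subset C'$. But $k(X)$ and $k(B)$ generate $k(\cZ)$, so $C'=\Omega$. This is a contradiction.
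\end{proof}

\chapter{Split Points}\label{C:split}

This chapter is where completeness is used. We show that it forces the opposite of Proposition \ref{P:rank}, first at split points and then at the generic point. In the last section we give a way of finding split points.

\section{Split Points of a Complete Variety}

\begin{lem}\label{L:split}
Let $F$ be a proper $k$-scheme and let $A/F$ be an abelian scheme of dimension $g$. Let $z\in F(k)$ be an ordinary split point with $\dim\cO_{F,z}\geq g$. Then there is a primitive $v\in T(A_z)$ such that
\begin{equation*}
\dim\hat\cO_{F,z}/I_v\geq1.
\end{equation*}
\end{lem}

\begin{proof}
Choose an elliptic curve in $A_z$, and let $\varepsilon$, $v$, $H$ and $(W,w)$ be as in Lemma \ref{L:W}. Since $I_{v,H}$ has $g-1$ generators, $W$ has positive dimension at $w$. So it contains an integral curve through $w$. Let $Y$ be the smooth complete curve with the same function field, and let $c\in Y(k)$ lie over $w$. As $F$ is proper we get a morphism $Y\to F$. It is nonconstant and sends $c$ to $z$.

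On the generic fiber of $A_Y$, the image of $\varepsilon$ is an elliptic curve. It is a quotient of an abelian variety with good reduction everywhere, so it extends to an elliptic scheme $\mathcal{E}/Y$. By the N\'eron property, $\varepsilon$ extends to a composition
\begin{equation*}
A_Y\to\mathcal{E}\overset{i}{\to}A_Y.
\end{equation*}
The $j$-invariant of $\mathcal{E}$ is constant because $Y$ is complete. Over $R'=\hat\cO_{Y,c}$ we may give $\mathcal{E}$ a level $N$ structure. The modular curve is finite over the $j$-line and $R'$ is a domain, so $\mathcal{E}_{R'}$ is a constant deformation. Theorem \ref{T:ST} now gives
\begin{equation*}
q_A(ix,y)=q_{\mathcal{E}}(x,i^\dagger y)=1\quad\text{in }R'
\end{equation*}
for all $x\in T(\mathcal{E}_c)$ and $y\in T(A_z)$. In particular $q_A(v,y)^d=q_A(\varepsilon v,y)=1$. The group $1+\m_{R'}$ is torsion free, so $q_A(v,y)=1$ in $R'$.

Thus $\hat\cO_{F,z}\to R'$ factors through $\hat\cO_{F,z}/I_v$. Since $Y\to F$ is nonconstant, its image is a domain with nonzero maximal ideal, and so has positive dimension.
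\end{proof}

\section{Passage to the Generic Point}

The ideals $I_v$ are not algebraic, but their truncations are. This lets us pass to the generic point one level at a time. We use the notation of Section \ref{S:family}.

\begin{prop}\label{P:generic}
Let $\cZ\subset B\times X$ be a covering family of relative dimension $m\geq g$ which is proper over $B$. Suppose that the split points of $X(k)$ are dense. Then there is a primitive $v\in T(A_\eta)$ such that $\dim R_\eta/I_v\geq1$.
\end{prop}

\begin{proof}
For an ordinary geometric point $z$ and $v\in T(A_z)$, say that $v$ is \emph{$n$-thick} if
\begin{equation*}
\m^{p^n-1}\not\subset I_v+\m^{p^n}\quad\text{in }R_z.
\end{equation*}
This depends only on $v$ modulo $p^n$. By Nakayama's lemma it is equivalent to $\m^{p^n-1}\not\subset I_v$. Hence $(n+1)$-thick implies $n$-thick, and $\dim R_z/I_v\geq1$ if and only if $v$ is $n$-thick for all $n$. The primitive $n$-thick vectors at $\eta$ thus form a decreasing sequence of compact sets, and it suffices to show that each is nonempty.

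Fix $n$. Let $U\subset\cZ$ be a dense affine open set over which $A$ is ordinary, and let $U'\to U$ be a connected finite \'etale cover over which $T_n$ is constant. After shrinking $U$, each of the finitely many classes $q_n(x,y)$ is the Kummer class of a unit $h_{x,y}$ on $U'$. Let $\Delta$ be the kernel of multiplication on $\cO(U')\otimes_{\cO(B)}\cO(U')$. For $v\in T_n(U')$ and $j\in\{p^n-1,p^n\}$ put
\begin{equation*}
P_{v,j}=\big(\cO(U')\otimes_{\cO(B)}\cO(U')\big)\big/\big(\Delta^j+(h_{v,y}^{-1}\otimes h_{v,y}-1:y\in T_n(U'))\big).
\end{equation*}
This is a finite $\cO(U')$-module through the left factor.

Let $z'$ be a geometric point of $U'$ over $z$. In $R_z$ the units $h_{v,y}$ and $q(v,y)$ differ by a $p^n$th power, so
\begin{equation*}
h_{v,y}/h_{v,y}(z')\equiv q(v,y)\pmod{\m^{p^n}}.
\end{equation*}
The fiber of $P_{v,j}$ at $z'$ is therefore $R_z/(I_v+\m^j)$. So $v$ is $n$-thick at $z'$ exactly when the fibers for the two values of $j$ have different dimensions.

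Shrink $U$ again so that all the $P_{v,j}$ are locally free. Then whether $v\in T_n(U')$ is $n$-thick does not depend on $z'$. The image of $U$ in $X$ contains a dense open set, so $U$ contains a split $k$-point $z$. The fiber of $\cZ\to B$ through $z$ is proper and has dimension at least $m$ at $z$. By Lemma \ref{L:split} there is a primitive $n$-thick vector at $z$, and hence there is one at $\eta$.
\end{proof}

\section{Density of Split Points}

Fix an ordinary elliptic curve $E$ over $\Fbar$. By the \emph{product deformation} of $E^g$ we mean the product of the universal deformations of the $g$ factors, over $k[[s_1,\ldots,s_g]]$.

\begin{prop}\label{P:dense}
Let $S$ be a smooth $k$-variety, let $A/S$ be an abelian scheme, and let $z\in S(k)$ be a point with $A_z\simeq E^g$ as polarized abelian varieties. Suppose that the product deformation is the pullback of $A$ along a local homomorphism $\hat\cO_{S,z}\to k[[s_1,\ldots,s_g]]$. Then the split points of $S(k)$ are Zariski dense.
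\end{prop}

\begin{proof}
Put $R=\hat\cO_{S,z}$. A generator of $T(E)$ gives a basis $e_1,\ldots,e_g$ of $T=T(E^g)$. Let
\begin{equation*}
v_0=e_1+\cdots+e_g,\qquad u_i=q(v_0,e_i)-1\in R.
\end{equation*}
On the product deformation $q(e_i,e_j)=1$ for $i\neq j$, and the elements $q(e_i,e_i)-1$ are coordinates. So the $u_i$ are linearly independent in $\m/\m^2$, and $R=R_0[[u_1,\ldots,u_g]]$ for a power series ring $R_0$ over $k$.

If the split points are not dense, there is a nonzero function $f$ on an affine neighborhood of $z$ which vanishes at all of them. Write $f=\sum_\alpha c_\alpha u^\alpha$ with $c_\alpha\in R_0$. Order the exponents by the last coordinate in which they differ, and let $\alpha$ be the smallest with $c_\alpha\neq0$. Choose powers $r_1=1,r_2,\ldots,r_g$ of $p$ with $r_i>\sum_{j<i}\alpha_jr_j$. Then $\sum r_i\beta_i>\sum r_i\alpha_i$ for every other $\beta$ with $c_\beta\neq0$. Hence the $R_0$-linear substitution
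\begin{equation*}
\theta:R\to R_0[[s]],\qquad u_i\mapsto s^{r_i}
\end{equation*}
satisfies $\theta(f)\neq0$. Let $r:T\to\Z_p$ be the linear form with $r(e_i)=r_i$. Since the $r_i$ are powers of $p$, we have
\begin{equation}\label{E:theta}
\theta(q(v_0,y))=(1+s)^{r(y)}\qquad\text{for all }y\in T.
\end{equation}

We reach a contradiction by showing that $\theta(f)$ lies in the $p^n$th power of the maximal ideal for every $n\geq1$. The field $\End(E)\otimes\Q$ is imaginary quadratic, and its action on $T(E)\otimes\Q_p$ is an embedding $\iota$ into $\Q_p$. Let $\bar\iota$ be the conjugate embedding. By weak approximation there are $b_1,\ldots,b_g\in\End(E)\otimes\Q$ with
\begin{equation*}
\iota(b_i)\equiv1,\qquad\bar\iota(b_i)\equiv r_i\pmod{p^n\Z_p}.
\end{equation*}
A nonzero integer multiple of $(b_i)$ is a homomorphism $b:E\to E^g$, and $bb^\dagger$ is a multiple of the matrix $(b_i\bar b_j)$. In the decomposition \eqref{E:decomp} we may therefore take
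\begin{equation*}
v=\sum\iota(b_i)e_i,\qquad H=\Big\{\sum y_ie_i:\sum\bar\iota(b_i)y_i=0\Big\}.
\end{equation*}
Thus $v\equiv v_0\pmod{p^n}$, and $r(y)\equiv0\pmod{p^n}$ for $y\in H\cap T$.

Let $W$ be as in Lemma \ref{L:W}. All its $k$-points lie over split points, so $f$ is nilpotent near $w$. Hence a power of $f$ lies in $I_{v,H}$. Now $q(v,y)\equiv q(v_0,y)\pmod{\m^{p^n}}$, and $H\cap T$ is a direct summand of $T$. So the $g-1$ generators of $I_{v,H}$ are linearly independent in $\m/\m^2$. The ideal is therefore prime, and $f\in I_{v,H}$. By \eqref{E:theta}, $\theta$ sends each generator of $I_{v,H}$ into the $p^n$th power of the maximal ideal, as required.
\end{proof}

\chapter{Completing the Proof}\label{C:end}

We now compare the results of the last two chapters, and then check the hypotheses for abelian varieties and for curves.

\section{The General Criterion}

\begin{proof}[Proof of Theorem \ref{MT:criterion}]
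Suppose that $\dim Z\geq g$. After enlarging $K$, we may assume that $Z$ has a $K$-point lying over the generic point of $X$. Replacing $Z$ by a closed subvariety through this point, we may assume that $\dim Z=g$.

By spreading out, there are a finitely generated $k$-subalgebra of $K$, with spectrum $B$, and a closed subscheme $\cZ\subset B\times X$, flat and proper over $B$, whose base change to $K$ is $Z$. Its generic fiber is geometrically integral, so by flatness $\cZ$ is integral. It dominates $X$ because $Z$ does. Hence $\cZ$ is a covering family of relative dimension $g$.

Proposition \ref{P:generic} gives a primitive $v$ with $\dim R_\eta/I_v\geq1$. Proposition \ref{P:rank} says that this dimension is $0$, a contradiction.
\end{proof}

\section{Abelian Varieties and Curves of Compact Type}

We use the following two published results.
\begin{enumerate}
\item Over $\Fbar$, the monodromy representation on the $p$-adic Tate module has image $\GL_g(\Z_p)$, both for the ordinary locus of the moduli stack of principally polarized abelian varieties \cite[V.7]{FC90}, \cite{Ek91} and for that of the moduli stack of curves \cite{Ek91}. See also \cite{AP08}.
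\item The variety $\A_g$ is open in a projective variety $\A_g^*$, its minimal compactification, and the boundary has codimension $g$ \cite[V.2.5]{FC90}.
\end{enumerate}
An open subgroup of $\GL_g(\Z_p)$ is Zariski dense in $\GL_g$, so it acts irreducibly on $\Sym^2\Q_p^g$. For the rest of the section $k=\Fbar$.

\begin{proof}[Proof of Theorem \ref{MT:Ag}]
The variety $X=\A_g$ is generically ordinary, and it has large monodromy by 1. Its split points are dense by Proposition \ref{P:dense}. A subvariety of $\A_{g,K}$ which contains a very general point dominates $X$, so Theorem \ref{MT:criterion} gives the upper bound.

For the second statement, the boundary of $\A_g^*$ has dimension $g(g-1)/2$. So $g(g-1)/2+1$ general hyperplanes through a given point of $\A_g$ have no common zero on the boundary. They cut out a projective scheme of pure dimension $g-1$, and we take a component through the point.
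\end{proof}

\begin{proof}[Proof of Corollary \ref{MC:degree}]
The subvarieties of $\A_g^*$ of degree at most $d$ have finitely many Hilbert polynomials. Those of dimension at least $g$ which miss the boundary are therefore parametrized by an open subscheme of finite type of the Hilbert scheme. Over each of its finitely many irreducible components, the universal family is flat with geometrically integral fibers, and so is irreducible. If it dominated $\A_g$, then after a field extension its geometric generic fiber would contain a very general point. This is excluded by Theorem \ref{MT:Ag}. So the union of the closures of the images of these families is a proper closed subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:Mg}]
Consider a chain of $g$ copies of $E$. It is a stable curve of compact type with Jacobian $E^g$. Let $S$ be a smooth variety which is an \'etale neighborhood of this curve in the moduli stack, and over which the Jacobian has a level $N$ structure. Deforming the $g$ components independently and lifting the points of attachment, we obtain a deformation of the curve whose Jacobian is the product deformation. So the split points of $S$ are dense by Proposition \ref{P:dense}.

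Let $X$ be the closure of the image of $S$ in $\A_g$. It is generically ordinary, its split points are dense, and it has large monodromy by 1. Forgetting the level structure gives a finite surjective map from $X$ to the closure of the locus of Jacobians.

Let $Z\subset\M^{\mathrm{ct}}_{g,K}$ be complete and contain a very general point. The Torelli map $\tau$ is injective on smooth curves, so $\tau(Z)$ is complete of the same dimension as $Z$. Let $Z'\subset X_K$ be a component of the preimage of $\tau(Z)$ which surjects onto it. Then $Z'$ is complete of the same dimension, and it contains a point over the generic point of $X$. By Theorem \ref{MT:criterion}, $\dim Z=\dim Z'\leq g-1$.
\end{proof}

\end{document}
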